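\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\prim}{prim}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Res}{Res}

\title[Hypersurfaces with many Hodge classes]{On a conjecture of Griffiths and Harris on hypersurfaces with many Hodge classes}
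\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Griffiths and Harris conjectured that for $3\leq r\leq d$ the smooth surfaces of degree $d$ in $\Ps^3$ with Picard number at least $r$ form a locus of codimension $(r-1)(d-3)-\binom{r-3}{2}$. We prove this for every $r$ as soon as $d$ exceeds an absolute constant. We also prove the analogous statement for hypersurfaces of large degree in $\Ps^{2k+1}$: the largest dimension of a family with $m\leq d-1$ independent primitive Hodge classes, $m\geq 2$, is attained by the hypersurfaces containing $m$ $k$-planes in a common $(k+1)$-plane.

Beyond the range of the conjecture we determine the smallest codimension asymptotically for all $m=o(d^2)$.
\end{abstract}
\maketitle

\section{Introduction}\label{secInt}

Let $k\geq 1$ and $d\geq 2k+2$ be integers, let $S=\C[x_0,\dots,x_{2k+1}]$, and let $U_d\subset S_d$ be the set of forms $f$ for which $X=V(f)\subset \Ps^{2k+1}$ is smooth. Write $\rho(X)$ for the dimension of the space $H^{2k}(X,\Q)\cap H^{k,k}(X)$ of Hodge classes. For $k=1$ this is the Picard number. For $m\geq 1$ put
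\[ \NL_{d,m}=\{f\in U_d \mid \rho(X)\geq m+1\}.\]
This is the union of the Hodge loci $\NL(\gamma_1,\dots,\gamma_m)$, taken over all tuples of Hodge classes with linearly independent primitive parts. By Cattani, Deligne and Kaplan \cite{CDK} it is a countable union of closed subvarieties of $U_d$. We denote by $\mu(d,m)$ the smallest codimension of a subvariety contained in $\NL_{d,m}$.

For surfaces, Green \cite{Gre1,Gre2} and Voisin \cite{Voi1} showed that $\mu(d,1)=d-3$, and that for $d\geq5$ only the surfaces containing a line attain this value. Otwinowska \cite{Otw1} obtained the corresponding result for arbitrary $k$ and large $d$. For two $k$-planes $\Pi_1,\Pi_2$, Kloosterman \cite[Section 3]{Klo} shows that $\NL([\Pi_1],[\Pi_2])$ is smooth and computes its dimension. It is natural to ask whether linear subvarieties continue to give the largest families when one allows any number of arbitrary Hodge classes. For surfaces there is a precise prediction.

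\begin{conjecture}[{Griffiths--Harris, see \cite{GH,Dan}}]\label{conGH}
Let $k=1$ and $3\leq r\leq d$. Then
\[ \mu(d,r-1)=(r-1)(d-3)-\binom{r-3}{2},\]
which is the codimension of the family of surfaces containing $r-1$ coplanar lines.
\end{conjecture}

Dan \cite{Dan} proved this when $d$ is large compared with $r$. To our knowledge this is the best previous result. We remove the dependence on $r$.

\begin{theorem}\label{thmSurf}
There is an integer $d_0$ such that Conjecture~\ref{conGH} holds for all $d\geq d_0$ and all $3\leq r\leq d$.
\end{theorem}

This is the case $k=1$ of a result in every even dimension. For $0\leq m\leq d$ put
\begin{gather*}
P(m)=\sum_{i=0}^{m-1}\binom{d-i+k}{k}=\binom{d+k+1}{k+1}-\binom{d-m+k+1}{k+1},\\
b(m)=P(m)-(k+1)m-k(k+2).
\end{gather*}
If $k=1$ and $m\geq2$ then $b(m)=m(d-3)-\binom{m-2}{2}$. Let $\cL_m\subset U_d$ be the closure of the set of hypersurfaces containing $m$ distinct $k$-planes which lie in a common $(k+1)$-plane.

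\begin{theorem}\label{thmMain}
For every $k\geq 1$ there is an integer $d_0(k)$ such that for all $d\geq d_0(k)$ and all $2\leq m\leq d-1$ we have
\[ \mu(d,m)=\codim \cL_m=b(m).\]
Moreover, $\cL_m$ is the only irreducible closed subvariety of this codimension contained in $\NL_{d,m}$, unless $k=1$ and $m\leq 3$. In that case the general member of any such subvariety contains $m$ lines.
\end{theorem}

The exception is necessary, since two or three skew lines give the same codimension as coplanar ones.

The components of a section by a $(k+1)$-plane give at most $d-1$ independent primitive classes, so the behaviour must change at $m=d$. We can describe it asymptotically. Write $\{x\}=x-\lfloor x\rfloor$ and put
\[ \varphi(x)=\lfloor x\rfloor+1-(1-\{x\})^{k+1}.\]
Note that $x\leq\varphi(x)\leq (k+1)x$ for $x\geq0$.

\begin{theorem}\label{thmAsy}
For every $k\geq1$ and $\epsilon>0$ there is a $\delta>0$ such that for all sufficiently large $d$ and all $1\leq m\leq \delta d^2$ we have
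\[ \left|\mu(d,m)-\frac{d^{k+1}}{(k+1)!}\,\varphi\Big(\frac md\Big)\right|\leq \epsilon m d^k.\]
\end{theorem}

For instance, the very general member of a family of surfaces of codimension $c=o(d^3)$ has Picard number at most $1+(2+o(1))c/d$, and the constant $2$ is optimal (Corollary~\ref{corRank}). We have not computed $d_0$. Our estimates would give a very large value, and they do not decide Conjecture~\ref{conGH} in the finitely many remaining degrees.

Let us describe the method. Otwinowska \cite{Otw1,Otw2} studies Hodge loci of codimension at most $Bd^k$, where $B$ is fixed and $d$ is large in terms of $B$. For our theorems $B$ has to grow like $d$, or even like $d^2$, so we need estimates which are linear in the codimension. The main step is Proposition~\ref{prpSupport}: on a family of codimension $c\leq \delta d^{k+2}$, the Hodge classes of a very general member are spanned by a power of the hyperplane class and by subvarieties of total degree $O(c/d^k)$.

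To prove this we use the Artinian Gorenstein ideal of a Hodge class, as in \cite[Section 3]{Klo}, together with its analogues for poles of higher order. The idea of controlling these ideals by differentiating along the reduced Hodge locus is due to Voisin \cite{Voi2} and Otwinowska \cite{Otw1,Otw2}. We combine it with a subadditivity property of products of spaces of forms and with the observation that a bounded pole order suffices. A monodromy argument for linear systems with a base locus, of the kind used in \cite{OS}, then produces the subvarieties.

When $m$ is comparable with $d$, the constants in this estimate are too weak to give an exact bound directly. We therefore apply it twice. The first application finds a $(k+1)$-plane carrying a positive proportion of the classes. The second, applied to the hypersurfaces with a fixed section by this plane, shows that each further class outside the plane costs too many conditions.

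Section~\ref{secPrelim} collects estimates for spaces of forms and Hilbert functions. Section~\ref{secIdeal} introduces the higher ideals of a Hodge class, and Section~\ref{secSupport} uses them to construct subvarieties. Theorem~\ref{thmMain} is proved in Section~\ref{secGH} and Theorem~\ref{thmAsy} in Section~\ref{secAsy}.

\section{Preliminaries}\label{secPrelim}

From now on $k$ is fixed, $N=2k+2$ and $\Ps=\Ps^{2k+1}$. Constants depend only on $k$ and on auxiliary parameters called $\theta$ and $\eta$. They never depend on $d$, on $m$ or on the family considered. By ``$d$ is large'' we mean that $d$ exceeds such a constant. We write $h_I$ for the Hilbert function of $S/I$, $h_C$ for that of a subscheme $C$, and $h$ for the hyperplane class.

\subsection{Products of spaces of forms}
For a linear subspace $A\subset S_s$ put $\df(A)=\codim A/\dim S_s$. If $B\subset S_t$ is a second subspace, then $AB\subset S_{s+t}$ denotes the span of all products.

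\begin{lemma}\label{lemProd}
We have $\df(AB)\leq \df(A)+\df(B)$. In particular $\df(AS_t)\leq\df(A)$.
\end{lemma}

\begin{proof}
Fix a monomial order. Passing to initial spaces preserves dimensions, and the initial space of $AB$ contains the product of the initial spaces. So we may assume that $A$ and $B$ are spanned by monomials.

Choose a monomial of degree $s+t$ uniformly at random, write it as a product of $s+t$ variables, and choose $s$ of these factors uniformly at random. This gives a factorization $x^\alpha x^\beta$ with $|\alpha|=s$ and $|\beta|=t$. The probability of a given $\alpha$ is proportional to
\[ \sum_{|\beta|=t}\prod_i\binom{\alpha_i+\beta_i}{\alpha_i}.\]
This is the coefficient of $z^t$ in $(1-z)^{-s-N}$, which does not depend on $\alpha$. Hence $x^\alpha$ is uniformly distributed, and by symmetry so is $x^\beta$. If $x^{\alpha+\beta}\notin AB$ then $x^\alpha\notin A$ or $x^\beta\notin B$. Taking probabilities gives the inequality.
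\end{proof}

\subsection{Hilbert functions of linear sections}
In this subsection $C\subset\Ps$ is reduced of pure dimension $n\geq1$ and degree $e$, and $\Gamma$ is its intersection with a general linear space of codimension $n$. We call $\Gamma$ the \emph{general section} of $C$.

\begin{lemma}\label{lemHilb}
For $t\geq0$ we have
\begin{equation}\label{eqSection}
h_C(t)\geq \sum_{j=0}^t\binom{t-j+n-1}{n-1}h_\Gamma(j).
\end{equation}
Moreover:
\begin{enumerate}
\item $h_\Gamma(j)\geq\min(j+1,e)$, and hence $h_C(t)\geq \sum_{i=0}^{\min(e-1,t)}\binom{t-i+n}{n}$;
\item if $\Gamma$ is not collinear then $h_\Gamma(j)\geq \min(j+2,e)$ for $j\geq1$;
\item if no line contains more than $e/2$ points of $\Gamma$ then $h_\Gamma(j)\geq\min(2j+1,e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a general hyperplane $H$ we have $h_C(t)-h_C(t-1)\geq h_{C\cap H}(t)$. Applying this $n$ times gives \eqref{eqSection}. The function $h_\Gamma$ increases strictly until it reaches $e$, which gives (1) and (2).

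For (3), recall that a set of at most $2j+1$ points, no $j+2$ of them collinear, imposes independent conditions in degree $j$. This is \cite[Proposition 1]{EGH} in the plane, and the general case follows by a general projection. If $e\leq 2j+1$ it applies to $\Gamma$ itself. Suppose $e>2j+1$. If some line contains $j+1$ points of $\Gamma$, apply it to these points together with $j$ points off that line. Otherwise apply it to any $2j+1$ points of $\Gamma$.
\end{proof}

When $n=k$ and $t=d$ we write $\omega_j=\binom{d-j+k-1}{k-1}$ for the coefficients in \eqref{eqSection}. Thus $P(m)=\sum_{j=0}^d\omega_j\min(j+1,m)$.

We also need the classical trisecant lemma in a form valid for reducible varieties.

\begin{lemma}\label{lemTrisec}
Suppose that a line $\ell$ contains at least three points of $\Gamma$. Then the components of $C$ through the points of $\Gamma\cap\ell$ lie in a common $(n+1)$-plane.
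\end{lemma}

\begin{proof}
Let first $n=1$, and let $p_1,p_2,p_3\in\Gamma\cap\ell$ be distinct. The hyperplane is general, so it is transverse to $C$, and the points of $\Gamma\cap\ell$ stay collinear when it is moved slightly. Any two of them can be moved independently along $C$. Fixing $p_1$ and moving $p_2$, we see that the branches of $C$ at $p_2$ and $p_3$ have the same image under projection from $p_1$. Hence their tangent lines are coplanar. This holds for an open set of pairs $(p_2,p_3)$. By Terracini's lemma, the join of the components through $p_2$ and $p_3$ has dimension at most two. It contains a two-dimensional family of lines, so it is a plane. Every point of $\Gamma\cap\ell$ stays in this plane when the hyperplane moves, so the component through it lies in the plane.

For $n>1$, let $C'$ be the union of the components in question. By the case $n=1$ and Bertini's theorem, a general curve section of $C'$ is a plane curve. In particular it is connected, and so are $C'$ and all the intermediate sections. For a connected reduced scheme of positive pure dimension, a general hyperplane section spans a hyperplane in its linear span. Hence $C'$ spans an $(n+1)$-plane.
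\end{proof}

\subsection{Counting parameters}
Let $\Lambda\subset\Ps$ be either a $(k+1)$-plane or the empty set. In the second case $I(\Lambda)$ denotes the ideal generated by all the variables.

\begin{definition}
A \emph{$\Lambda$-family} is an irreducible closed subvariety $Z$ of $L\cap U_d$, where $L\subset S_d$ is a translate of $I(\Lambda)_d$. Its \emph{codimension} is its codimension in $L$. If $\Lambda=\emptyset$, so that $L=S_d$, we simply call $Z$ a \emph{family}.
\end{definition}

All members of a $\Lambda$-family have the same intersection with $\Lambda$. We always fix a countable algebraically closed field $\F\subset\C$ over which $\Lambda$, $L$ and $Z$ are defined. A point $f\in Z$ is \emph{generic} if it lies on no proper closed subvariety defined over $\F$. Then $\dim Z$ is the transcendence degree over $\F$ of the coefficients of $f$. Put $d_\Lambda=d$ if $\Lambda=\emptyset$ and $d_\Lambda=d-1$ otherwise, and put $K_0=(k+1)(k+2)$.

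\begin{lemma}\label{lemCount}
Let $Z$ be a $\Lambda$-family of codimension $c$ and let $f\in Z$ be generic. Suppose that $X$ contains distinct irreducible $k$-dimensional subvarieties of degrees $e_1,\dots,e_n$, none of them contained in $\Lambda$. Let $C$ be their union. Then
\[ c\geq h_C(d_\Lambda)-K_0\sum_{i=1}^n e_i^{k+1}.\]
\end{lemma}

\begin{proof}
Let $Y$ be a component of $C$, of degree $e$. After a change of coordinates over $\F$ we may assume that $Y$ does not meet $V(x_0,\dots,x_k)$. For each $i>k$, the projection of $Y$ with coordinates $x_0,\dots,x_k,x_i$ is a hypersurface of degree at most $e$, whose equation is monic in $x_i$. The variety $Y$ is a component of the zero set of these $k+1$ equations. They have at most $(k+1)\binom{e+k+1}{k+1}\leq K_0e^{k+1}$ coefficients. So $C$ is defined over an extension of $\F$ of transcendence degree at most $K_0\sum e_i^{k+1}$.

The form $f$ lies in the affine space $L\cap I(C)_d$, which is defined over this extension. The codimension of this space in $L$ is the dimension of the image of $I(\Lambda)_d$ in $(S/I(C))_d$. If $\Lambda=\emptyset$ this is $h_C(d)$. Otherwise it is at least $h_C(d-1)$, because $I(\Lambda)$ contains a linear form which vanishes on no component of $C$. Adding transcendence degrees gives the result.
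\end{proof}

\section{Construction of the higher ideals of a Hodge class}\label{secIdeal}

We work with real cohomology classes. This will allow us to treat all the Hodge classes on a hypersurface by means of a single class.

\begin{construction}\label{conIdeals}
Let $f\in U_d$ and $\gamma\in H^{2k}(X,\R)$. Let $\Omega$ be the contraction of $dx_0\wedge\dots\wedge dx_{2k+1}$ with the Euler vector field. For $j\geq1$ define
\[ \lambda_j:S_{jd-N}\to\C,\qquad \lambda_j(A)=\Big\langle \gamma,\Res\frac{A\,\Omega}{f^j}\Big\rangle.\]
Let $I_j$ be the homogeneous ideal with
\[(I_j)_t=\{A\in S_t\mid \lambda_j(AS_{jd-N-t})=0\}.\]
\end{construction}

We use the following facts from Griffiths' theory, see \cite{Gri} or \cite[Chapter 6]{VoiBook}. The residues with pole order $j$ span $F^{2k+1-j}H^{2k}(X)_{\prim}$. Hence $\gamma$ has type $(k,k)$ if and only if $\lambda_k=0$. For a Hodge class with nonzero primitive part, $I_{k+1}$ is the ideal $I(\gamma)$ of \cite[Section 3]{Klo}. From $\lambda_j(A)=\lambda_{j+1}(fA)$ we get $I_{j+1}\subset I_j$. Since exact forms have residue zero,
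\begin{equation}\label{eqParts}
j\,\lambda_{j+1}(A\,\partial_if)=\lambda_j(\partial_iA)\qquad (A\in S_{jd-N+1}).
\end{equation}
Finally, transport $\gamma$ to nearby hypersurfaces, and indicate the equation by a superscript. Differentiation under the integral sign gives, for $G\in S_d$ and $i\geq1$,
\begin{equation}\label{eqDer}
\frac{d^i}{dz^i}\lambda_j^{f+zG}(A)\Big|_{z=0}=(-1)^i\,j(j+1)\cdots(j+i-1)\,\lambda_{j+i}(G^iA).
\end{equation}

Let $Z^\circ\subset U_d$ be a connected and simply connected complex submanifold, along which we transport $\gamma$. Call $f\in Z^\circ$ \emph{regular} if each of the numbers $h_{I_j}(t)$ with $j\leq N$ attains its maximum over $Z^\circ$ at $f$. The regular points form the complement of a proper analytic subset.

\begin{lemma}\label{lemDiff}
Let $f$ be regular, $j\leq N$ and $2t\leq jd-N$. Then $T_fZ^\circ\cdot (I_j)_t\cdot(I_j)_t\subset I_{j+1}$.
\end{lemma}

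\begin{proof}
Let $G\in T_fZ^\circ$ be tangent to an arc $f_z$ in $Z^\circ$. Near $f$ the spaces $(I_j)_t$ form a holomorphic vector bundle. So $A,B\in(I_j)_t$ extend to sections $A_z,B_z$. For $R\in S_{jd-N-2t}$ differentiate the identity $\lambda_j^{f_z}(A_zB_zR)=0$ at $z=0$. This gives
\[ \lambda_j(\dot ABR)+\lambda_j(A\dot BR)-j\,\lambda_{j+1}(GABR)=0.\]
The first two terms vanish because $A,B\in I_j$.
\end{proof}

\begin{lemma}\label{lemBound}
Let $0<\theta\leq\frac14$, $t=\lfloor\theta d\rfloor$ and $r=2^{k+2}-1$. There is a constant $K_1$ such that the following holds for large $d$. Suppose that $Z^\circ$ has codimension $c$ in a translate of $I(\Lambda)_d$, and that $\gamma$ has type $(k,k)$ along $Z^\circ$. Then at every regular point, and for every nonzero $w\in I(\Lambda)_1$,
\[ \codim\,(I_N:w^r)_t\leq K_1c.\]
\end{lemma}

\begin{proof}
The space $T=\{G\in S_{d-1}\mid wG\in T_fZ^\circ\}$ has codimension at most $c$. For $k\leq j\leq N$ put $r_j=2^{j-k}-1$ and $\fa_j=(I_j:w^{r_j})_t$. Then $r_N=r$, and $\fa_k=S_t$ because $\lambda_k=0$.

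Let $k\leq j<N$ and put $J=(I_{j+1}:w^{r_{j+1}})$. Since $r_{j+1}=2r_j+1$, Lemma~\ref{lemDiff} in degree $t+r_j$ gives
\[ T\fa_j^2\subset J_{d-1+2t}.\]
Put $\sigma=(j+1)d-N-r_{j+1}$. The spaces $J_t$ and $J_{\sigma-t}$ are the two kernels of the pairing $(A,B)\mapsto\lambda_{j+1}(w^{r_{j+1}}AB)$ on $S_t\times S_{\sigma-t}$. So they have the same codimension. For large $d$ we have $\sigma-t\geq d-1+2t$. Lemma~\ref{lemProd} now yields
\begin{align*}
\codim\fa_{j+1}=\codim J_{\sigma-t}&\leq \big(\df(T)+2\df(\fa_j)\big)\dim S_{\sigma-t}\\
&\leq \frac{\dim S_{Nd}}{\dim S_t}\,(c+2\codim\fa_j).
\end{align*}
The quotient $\dim S_{Nd}/\dim S_t$ is bounded by a constant. The lemma follows after $k+2$ steps.
\end{proof}

Each step of this induction loses a constant factor, so we cannot continue it indefinitely. From pole order $N$ on, integration by parts takes its place.

\begin{lemma}\label{lemLinear}
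Let $\gamma$ be of type $(k,k)$ on $X$, and let $\fb\subset(I_N)_a$ be a subspace, where $a\leq d/2$. Then $\gamma$ has type $(k,k)$ on a neighborhood of $f$ in $f+\fb S_{d-a}$.
\end{lemma}

\begin{proof}
We claim that $\fb^{\,i}\subset I_{N+i-1}$ for all $i\geq1$. This holds for $i=1$. Assume it for $i$, and take $A\in\fb^{\,i+1}$ and a form $B$ with $\deg AB=(N+i)d-N$. Then
\[ \deg B=(N+i)d-N-(i+1)a\geq Nd-N.\]
This exceeds the socle degree $N(d-2)$ of the Jacobian ring of $f$. Hence $B=\sum_l B_l\,\partial_lf$, and \eqref{eqParts} gives
\[ (N+i-1)\,\lambda_{N+i}(AB)=\sum_l\lambda_{N+i-1}\big(\partial_l(AB_l)\big).\]
Each $\partial_l(AB_l)$ lies in the ideal generated by $\fb^{\,i}$. So the right-hand side vanishes, which proves the claim.

In particular $G^i\in I_{N+i-1}\subset I_{k+i}$ for all $G\in\fb S_{d-a}$ and $i\geq1$. By \eqref{eqDer} all Taylor coefficients of $z\mapsto\lambda_k^{f+zG}$ vanish.
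\end{proof}

\section{Subvarieties supporting the Hodge classes}\label{secSupport}

\begin{lemma}\label{lemMonodromy}
Let $d\geq9$, let $\gamma\in H^{2k}(X,\R)$ be of type $(k,k)$, and let $\fb\subset(I_N)_a$ be a subspace, where $a\leq d/3$. Put $B=V(\fb)$. Then $\gamma$ is the sum of a multiple of $h^k$ and a class in the image of $H_{2k}(X\cap B,\R)$.
\end{lemma}

\begin{proof}
We may assume that $\fb\neq0$. Consider the affine space $M=f+\fb^2S_{d-2a}$, and let $\Delta\subset M$ be the set of singular members. Every member of $M$ has the same $1$-jet as $f$ at each point of $B$, so it has no singular point on $B$. Since $d-2a\geq3$, the space $\fb^2S_{d-2a}$ generates the $2$-jets at any point of $\Ps\setminus B$ and the $1$-jets at any two such points. It follows that $\Delta$ is an irreducible hypersurface, and that its general member has exactly one singular point, which is a node outside $B$. The group $\pi_1(M\setminus\Delta)$ is generated by meridians around such members.

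We first show that $\gamma$ is invariant under this group. By Lemma~\ref{lemLinear} and analytic continuation, every parallel transport $\gamma'$ of $\gamma$ in $M\setminus\Delta$ has type $(k,k)$. Let $g\in\Delta$ be general, with node $x$. Consider a disc $g+zG$ in $M$ with $G(x)\neq0$, and let $\nu$ be the vanishing cycle. The local monodromy changes $\gamma'$ by $\pm\langle\gamma',\nu\rangle\nu$. If this were nonzero, then $\nu$ would have type $(k,k)$ for all small $z\neq0$. Choose $A\in S_{d-N}$ with $A(x)\neq0$. The period over $\nu$ of the holomorphic form $\Res(A\Omega/(g+zG))$ is asymptotic to a nonzero multiple of $z^{k-1/2}$, as one sees by rescaling Morse coordinates at $x$. So $\nu$ does not have type $(k,k)$, and $\gamma$ is invariant.

Let $\mathcal X\subset\Ps\times M$ be the universal hypersurface. Its open subset $\mathcal Y$ lying over $\Ps\setminus B$ is a bundle of affine spaces over $\Ps\setminus B$. At the remaining points $\mathcal X\to M$ is smooth. Hence $\mathcal X$ is smooth. By the theorem of the fixed part \cite[Th\'eor\`eme 4.1.1]{Del}, the invariant class $\gamma$ is the restriction of a class $\tilde\gamma$ on a smooth compactification of $\mathcal X$. The restriction of $\tilde\gamma$ to $\mathcal Y$ lies in
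\[ W_{2k}H^{2k}(\mathcal Y,\R)=W_{2k}H^{2k}(\Ps\setminus B,\R),\]
and this is the image of $H^{2k}(\Ps,\R)$ by \cite[Corollaire 3.2.17]{Del}. After subtracting a multiple of $h^k$, the class $\gamma$ therefore vanishes on $X\setminus B$. By duality it comes from $H_{2k}(X\cap B,\R)$.
\end{proof}

By the Lefschetz hyperplane theorem, every $(k+1)$-dimensional subvariety of $X$ has degree divisible by $d$. In particular, if $\Lambda$ is a $(k+1)$-plane then $X\cap\Lambda$ is a hypersurface in $\Lambda$, whose class is $h^k$.

\begin{proposition}\label{prpSupport}
Let $0<\theta\leq\frac14$ and $D=d+k\lfloor\theta d\rfloor$. There are constants $K\geq1$ and $\delta>0$ such that the following holds for large $d$. Let $Z$ be a $\Lambda$-family of codimension $c\leq2\delta d^{k+2}$. Then there are a generic $f\in Z$ and a reduced subscheme $C\subset X$, empty or of pure dimension $k$ and with no component in $\Lambda$, such that:
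\begin{enumerate}
\item every Hodge class of $X$ remains a Hodge class along $Z$ near $f$;
\item the Hodge classes of $X$ are spanned by $h^k$, the components of $X\cap\Lambda$ and the components of $C$;
\item the general section of $C$ imposes independent conditions in degree $D$;
\item $\deg C\leq Kc/d^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z^\circ$ be a ball in the smooth locus of $Z$, and let $V$ be the space of rational classes which have type $(k,k)$ on all of $Z^\circ$. Choose $\gamma\in V\otimes\R$ lying in no proper subspace defined over $\Q$. Outside a countable union of proper analytic subsets, a point $f\in Z^\circ$ is generic, is regular for $\gamma$, and has $V$ as its space of Hodge classes. Fix such a point. Then (1) holds.

Let $t$ and $r$ be as in Lemma~\ref{lemBound}, let $w$ run through a basis of $I(\Lambda)_1$, and put
\[ \fa=\bigcap_w\,(I_N:w^r)_t,\qquad \fb=\sum_w w^r\fa\subset(I_N)_{t+r}.\]
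Then $\codim\fa\leq NK_1c$ and $V(\fb)=V(\fa)\cup\Lambda$.

We claim that $\dim X\cap V(\fa)\leq k$. Otherwise this set contains an irreducible variety $Y$ of dimension $k+1$. Its degree is at least $d>t$. Lemma~\ref{lemHilb}(1) then gives
\[ \binom{t+k+2}{k+2}\leq h_Y(t)\leq\codim\fa\leq 2NK_1\delta d^{k+2},\]
which is false if $\delta$ is small enough.

Let $C$ be the union of the $k$-dimensional components of $X\cap V(\fa)$ not contained in $\Lambda$. Let $W$ be the rational span of the classes listed in (2). For large $d$ we have $t+r\leq d/3$, so Lemma~\ref{lemMonodromy} shows that $\gamma\in(V\cap W)\otimes\R$. By the choice of $\gamma$ this forces $V\subset W$, which is (2).

By the claim, general elements $g_1,\dots,g_k\in\fa$ form a regular sequence together with $f$. So the general section $\Gamma$ of $C$ is contained in a zero-dimensional complete intersection of type $(d,t,\dots,t)$ in $\Ps^{k+1}$. Such a scheme imposes independent conditions in all degrees at least $d-1+k(t-1)$. This proves (3).

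Finally, \eqref{eqSection}, statement (3) and Lemma~\ref{lemProd} give
\[ \binom{D+k}{k}\deg C\leq h_C(2D)\leq\df(\fa)\dim S_{2D}\leq \frac{\dim S_{2D}}{\dim S_t}\,NK_1c.\]
The quotient of dimensions is bounded by a constant, and $\binom{D+k}{k}\geq d^k/k!$. This proves (4).
\end{proof}

\begin{corollary}\label{corSmall}
Keep this notation. Let $s+1$ be the number of irreducible components of $X\cap\Lambda$, with $s=0$ if $\Lambda=\emptyset$. Suppose that $Z\subset\NL_{d,s+n}$, where $1\leq n\leq\delta d^2$, and that $c\leq2nd^k$. Then $C$ has at least $n$ components and $\deg C\leq2Kn$.

Moreover, let $0<\eta<1$, and let $C_\eta$ be the union of the components of $C$ of degree at most $2K/\eta$. Then $C_\eta$ has at least $(1-\eta)n$ components, and
\[ c\geq h_{C_\eta}(d_\Lambda)-K_\eta n\]
for a constant $K_\eta$.
\end{corollary}

\begin{proof}
The class $h^k$ and the components of $X\cap\Lambda$ span a space of dimension at most $s+1$. So the first statement follows from (2) and (4). At most $\eta n$ components of $C$ can have degree larger than $2K/\eta$. The degrees $e_i$ of the others satisfy $\sum e_i^{k+1}\leq(2K/\eta)^k\,2Kn$. Now apply Lemma~\ref{lemCount}.
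\end{proof}

\section{The conjecture of Griffiths and Harris}\label{secGH}

In this section we take $\theta=\frac14$, and $d$ is large. In particular $\binom{d+k}{k}\leq2d^k$ and $d\leq\delta d^2$. Hence $b(m)<P(m)\leq2md^k$, and Corollary~\ref{corSmall} applies with $n=m$ to every family in $\NL_{d,m}$ of codimension at most $b(m)$, for $2\leq m\leq d-1$.

\subsection{Reducible linear sections}

\begin{example}\label{exaFermat}
Let $\zeta_1,\dots,\zeta_{d-1}$ be distinct $d$-th roots of $-1$. For $1\leq i,j\leq d-1$, the Fermat hypersurface contains the $k$-plane
\[ \Pi_{ij}:\quad x_0=\zeta_ix_1,\quad x_2=\zeta_jx_3,\quad x_{2l}=\zeta_1x_{2l+1}\quad(2\leq l\leq k).\]
The planes with the same index $i$ lie in a common $(k+1)$-plane.

The primitive parts of the classes $[\Pi_{ij}]$ are linearly independent. Indeed, let two $k$-planes in a smooth hypersurface meet in dimension $a\geq-1$. By the excess intersection formula their intersection number is $(1-(1-d)^{a+1})/d$. So their primitive parts have intersection number $-(1-d)^{a+1}/d$. The Gram matrix of the $[\Pi_{ij}]_{\prim}$ is therefore a nonzero multiple of $M\otimes M$, where $M$ is the square matrix of size $d-1$ with diagonal entries $1-d$ and all other entries $1$. The eigenvalues of $M$ are $-1$ and $-d$, so $M$ is invertible.

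The smooth hypersurfaces containing a given subset of these planes form a connected family. Hence the corresponding primitive classes are independent on each of them.
\end{example}

\begin{lemma}\label{lemExist}
For $2\leq m\leq d-1$, the set $\cL_m$ is a family of codimension $b(m)$ contained in $\NL_{d,m}$.
\end{lemma}

\begin{proof}
A $(k+1)$-plane together with $m$ distinct hyperplanes in it depends on $k(k+2)+(k+1)m$ parameters. Containing these hyperplanes imposes $P(m)$ linear conditions on $f$. So the corresponding incidence variety with $f\in U_d$ is irreducible of dimension $\dim S_d-b(m)$. By Example~\ref{exaFermat} it is nonempty, and the $m$ primitive classes are independent at each of its points. Its projection to $U_d$ has finite fibers, because $m\geq2$ and a smooth hypersurface of degree at least three contains only finitely many $k$-planes.
\end{proof}

\begin{lemma}\label{lemPlanar}
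Let $Z$ be a family of codimension $c$, and let $f\in Z$ be generic. Suppose that the restriction of $f$ to some $(k+1)$-plane $\Lambda$ is a product of $s+1$ nonconstant forms, where $s\geq1$. Then $Z$ contains a $\Lambda$-family through $f$ whose codimension $c'$ satisfies
\[ c\geq b(s)+c'.\]
Moreover, if $c=b(s)$ then $X$ contains $s$ distinct $k$-planes in $\Lambda$.
\end{lemma}

\begin{proof}
The products of forms of degrees $e_0,\dots,e_s$ on $\Lambda$ form a variety of dimension
\[ 1+\sum_{i=0}^s\left(\binom{e_i+k+1}{k+1}-1\right).\]
The summand is a strictly convex function of $e_i$. Under the conditions $e_i\geq1$ and $\sum e_i=d$, the sum is therefore maximal exactly when $s$ of the degrees equal $1$.

Let $\F'$ be the algebraic closure of the field of definition over $\F$ of the pair $(\Lambda,f|_\Lambda)$. By the above, its transcendence degree over $\F$ is at most
\[ k(k+2)+(k+1)s+\binom{d-s+k+1}{k+1}=\binom{d+k+1}{k+1}-b(s).\]
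Let $Z'$ be the smallest closed subvariety of $U_d$ which is defined over $\F'$ and contains $f$. It is irreducible and contained in $Z\cap(f+I(\Lambda)_d)$. Its dimension is $\dim S_d-\binom{d+k+1}{k+1}-c'$. Adding transcendence degrees gives $\dim Z\leq\dim S_d-b(s)-c'$.

If $c=b(s)$, then the bound on the transcendence degree is attained. So $s$ of the factors are linear and the factors are generic. In particular the linear factors are pairwise nonproportional.
\end{proof}

It remains to find a $(k+1)$-plane whose section has at least $m+1$ components. We treat small and large $m$ separately.

\subsection{Few Hodge classes}

\begin{proposition}\label{prpFew}
There is a constant $\epsilon_0>0$ such that the following holds for large $d$ and $2\leq m\leq\epsilon_0d$. Let $Z\subset\NL_{d,m}$ be a family of codimension $c\leq b(m)$. Then some generic member of $Z$ contains $m$ distinct $k$-planes. Moreover, either these lie in a common $(k+1)$-plane, or $k=1$, $m\leq3$ and $c=b(m)$.
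\end{proposition}

\begin{proof}
Take $f$ as in Corollary~\ref{corSmall}. Let $C'$ be a union of $m$ components of $C$, of degrees $e_1,\dots,e_m$, and put $e=\sum e_i$. Then $e\leq2K\epsilon_0d$. Put $\beta=1/(2^kk!)$, and choose $\epsilon_0$ so small that
\[ 2K\epsilon_0\leq\tfrac12,\qquad 2K_0(2K\epsilon_0)^k\leq\tfrac\beta2,\qquad K_0\epsilon_0<\tfrac\beta2.\]
By Lemma~\ref{lemHilb}(1) we have $h_{C'}(d)\geq P(e)\geq P(m)+(e-m)\beta d^k$. Also $e_i^{k+1}\leq1+2(e_i-1)e^k$. Lemma~\ref{lemCount} gives
\[ 0>c-P(m)\geq(e-m)(\beta d^k-2K_0e^k)-K_0m\geq (e-m)\tfrac\beta2d^k-K_0\epsilon_0d.\]
Hence $e=m$, and $C'$ is a union of $k$-planes $\Pi_1,\dots,\Pi_m$. Assume from now on that they do not lie in a common $(k+1)$-plane.

Suppose that $k\geq2$. If $m=2$, the planes meet in dimension at most $k-2$, so
\[ h_{C'}(d)\geq P(2)+\binom{d+k-1}{k-1}-\binom{d+k-2}{k-2}\geq P(2)+d.\]
If $m\geq3$, the general section of $C'$ is not collinear by Lemma~\ref{lemTrisec}. Then Lemma~\ref{lemHilb}(2) gives
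\[ h_{C'}(d)\geq P(m)+\sum_{j=1}^{m-2}\omega_j\geq P(m)+\tfrac12(m-2)d.\]
In both cases Lemma~\ref{lemCount} yields $c\geq P(m)+m(d/6-K_0)$. For large $d$ this contradicts $c<P(m)$.

Suppose that $k=1$. Lines on $X$ which meet pairwise are coplanar, since concurrent lines lie in a tangent plane. So we may number the lines in such a way that $\Pi_m$ is disjoint from one of the others. Let $t_i$ be the number of $j<i$ for which $\Pi_j$ meets $\Pi_i$. Then $t_i\leq i-1$ and $t_m\leq m-2$.

By Proposition~\ref{prpSupport}(1) and \eqref{eqDer}, the space $T_fZ$ is contained in $\bigcap_i I([\Pi_i])_d$. Hence $c\geq\sum_i c_i$, where $c_i$ is the dimension of the image of $\bigcap_{j<i}I([\Pi_j])_d$ in $(S/I([\Pi_i]))_d$. If $\Pi_i=V(x_0,x_1)$ and $f=x_0A+x_1B$, then $I([\Pi_i])=\langle x_0,x_1,A,B\rangle$, see \cite[Section 3]{Klo}. Thus $S/I([\Pi_i])=R/\langle A,B\rangle$, where $R=\C[x_2,x_3]$ and the restrictions of $A$ and $B$ are coprime of degree $d-1$.

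The linear forms vanishing on $\Pi_j$ restrict to a one-dimensional subspace of $R_1$ if $\Pi_j$ meets $\Pi_i$, and to all of $R_1$ otherwise. Put $t=\max(t_i,2)$. Taking products, we see that the image of $\bigcap_{j<i}I([\Pi_j])_d$ in $R_d$ contains $gR_{d-t}$ for some nonzero $g\in R_t$. Let $q$ be a quadratic factor of $g$. A general combination of $A$ and $B$ is coprime to $q$, so the four-dimensional space $\langle A,B\rangle_d$ maps onto the two-dimensional space $R_d/qR_{d-2}$. It therefore meets $gR_{d-t}$ in dimension at most two. This shows that $c_i\geq\min(d-3,\,d-1-t_i)$, and so
\[ c\geq\sum_{i=1}^m\min(d-3,\,d-i)=m(d-3)-\binom{m-2}{2}=b(m).\]
For $m\geq4$ the inequality is strict, because $t_m\leq m-2$. Hence $m\leq3$ and $c=b(m)$.
\end{proof}

\subsection{Many Hodge classes}

\begin{proposition}\label{prpMany}
Let $d$ be large and $\epsilon_0d\leq m\leq d-1$. Let $Z\subset\NL_{d,m}$ be a family of codimension $c\leq b(m)$. Then there are a generic member $X$ of $Z$ and a $(k+1)$-plane $\Lambda$ such that $X\cap\Lambda$ has at least $m+1$ irreducible components.
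\end{proposition}

\begin{proof}
We first find a plane whose section has a number of components proportional to $d$. Since $m\geq\epsilon_0d$, there is a constant $0<\alpha\leq1$ with
\[ \sum_{0\leq j\leq m/8}j\,\omega_j\geq\alpha d^{k+1}.\]
Apply Corollary~\ref{corSmall} to $Z$, with $\eta=\alpha/4$. Let $\Gamma$ be the general section of $C_\eta$. It has $e\geq e_0$ points, where $e_0=\lceil(1-\eta)m\rceil$.

Suppose that no line contains more than $e/2$ of them. For $j\leq m/8$ we have $2j+1\leq e_0$. So Lemma~\ref{lemHilb}(3) gives
\[ h_{C_\eta}(d)\geq P(e_0)+\alpha d^{k+1}\geq P(m)+(\alpha-2\eta)d^{k+1}.\]
Then $c\geq P(m)+\frac\alpha2d^{k+1}-K_\eta d$, which is impossible for large $d$.

Hence more than $m/4$ points of $\Gamma$ are collinear. They lie on at least $\eta m/(8K)$ components of $C_\eta$. By Lemma~\ref{lemTrisec} these components lie in a $(k+1)$-plane $\Lambda$. Let $s+1$ be the number of components of $X\cap\Lambda$. Then $s\geq\kappa d$, where $\kappa=\eta\epsilon_0/(16K)$ is a constant.

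We now show that $s\geq m$. Suppose that $n=m-s$ is positive. By Lemma~\ref{lemPlanar}, $Z$ contains a $\Lambda$-family $Z'$ through $f$ of codimension
\begin{equation}\label{eqUpper}
c'\leq b(m)-b(s)\leq P(m)-P(s)=\sum_{i=0}^{n-1}\binom{d-s-i+k}{k}.
\end{equation}
In particular $c'\leq2nd^k$. We have $Z'\subset\NL_{d,s+n}$, and every member of $Z'$ meets $\Lambda$ in $X\cap\Lambda$. So Corollary~\ref{corSmall} applies to $Z'$. We use it with $\eta'=\kappa^k/(4\,k!)$. Together with Lemma~\ref{lemHilb}(1) it gives
\begin{equation}\label{eqLower}
c'\geq\sum_{i=0}^{n-1}\binom{d-1-i+k}{k}-2\eta'nd^k-K_{\eta'}n.
\end{equation}
The polynomial $\binom{x+k}{k}$ has nonnegative coefficients. Hence for $0\leq i<n$
\[ \binom{d-1-i+k}{k}-\binom{d-s-i+k}{k}\geq\binom{s-1+k}{k}-1\geq\frac{(\kappa d)^k}{k!}-1=4\eta'd^k-1.\]
Comparing \eqref{eqUpper} with \eqref{eqLower} and dividing by $n$, we obtain $2\eta'd^k\leq K_{\eta'}+1$. This is false for large $d$.
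\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmSurf} and~\ref{thmMain}]
By Lemma~\ref{lemExist} we have $\mu(d,m)\leq b(m)$. Let $Z\subset\NL_{d,m}$ be a family of codimension $c\leq b(m)$. If the second alternative of Proposition~\ref{prpFew} occurs, then $k=1$, $m\leq3$, $c=b(m)$, and a generic member contains $m$ lines.

In all other cases, Propositions~\ref{prpFew} and~\ref{prpMany} give a generic $f\in Z$ whose restriction to some $(k+1)$-plane is a product of $m+1$ nonconstant forms. Lemma~\ref{lemPlanar} shows that $c=b(m)$ and $f\in\cL_m$. Since $\cL_m$ is defined over $\Q$ and $f$ is generic, we get $Z\subset\cL_m$. Both are irreducible of the same dimension, so $Z=\cL_m$.

Theorem~\ref{thmSurf} is the case $k=1$, $m=r-1$.
\end{proof}

\section{Beyond the range of the conjecture}\label{secAsy}

\begin{proof}[Proof of Theorem~\ref{thmAsy}]
In this proof the constants implied by $O(\cdot)$ depend only on $k$. We have $\varphi(x)=(k+1)\int_0^x(1-\{y\})^k\,dy$. So $\varphi$ is Lipschitz, and for positive integers $e$ and $D$
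\begin{equation}\label{eqRiemann}
\sum_{u=0}^{e-1}\Big(1-\Big\{\frac uD\Big\}\Big)^k=\frac{D}{k+1}\,\varphi\Big(\frac eD\Big)+O\Big(\frac eD\Big).
\end{equation}

For the upper bound, take the first $m$ of the planes $\Pi_{ij}$ of Example~\ref{exaFermat} in lexicographic order. Write $m=q(d-1)+p$ with $0\leq p<d-1$. The smooth hypersurfaces containing these planes lie in $\NL_{d,m}$, and they form a family of codimension at most $qP(d-1)+P(p)$. By \eqref{eqRiemann} with $D=d-1$,
\[ \mu(d,m)\leq qP(d-1)+P(p)=\frac{d^{k+1}}{(k+1)!}\,\varphi\Big(\frac md\Big)+O(md^{k-1}).\]
This also shows that $\mu(d,m)\leq2md^k$ for large $d$.

For the lower bound, fix a small $\theta>0$. Take $D$ and $\delta$ from Proposition~\ref{prpSupport}, and decrease $\delta$ so that $\delta\leq\theta^2/2$. Let $Z\subset\NL_{d,m}$ be a family of codimension $\mu(d,m)$. Apply Corollary~\ref{corSmall} with $\eta=\theta$. Choose a subset $\Gamma$ of the general section of $C_\theta$ consisting of $e=\lceil(1-\theta)m\rceil$ points. It imposes independent conditions in degree $D$.

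Put $v(j)=h_\Gamma(j)-h_\Gamma(j-1)$. This is the Hilbert function of a standard graded algebra, and $\sum_j v(j)=e\leq\theta^2d^2/2$. So there is a $j_0\leq\theta d$ with $v(j_0)\leq j_0$. By Macaulay's theorem \cite[Theorem 4.2.10]{BH}, $v$ is nonincreasing from $j_0$ on. Write $e=qD+p$ with $0\leq p<D$. We claim that
\[ h_\Gamma(j_0+i)\geq qi+\min(i,p)\qquad(0\leq i\leq D).\]
Indeed, if $v(j_0+i)\geq q+1$ then $h_\Gamma(j_0+i)\geq(q+1)i$. Otherwise all later values of $v$ are at most $q$, and $h_\Gamma(j_0+i)\geq e-q(D-i)=qi+p$.

Let $\bar u$ be the remainder of $u$ modulo $D$. The number $qi+\min(i,p)$ counts the integers $0\leq u<e$ with $\bar u<i$. Inserting the claim in \eqref{eqSection} and exchanging the sums, we get
\[ h_{C_\theta}(d)\geq\sum_{u=0}^{e-1}\ \sum_{j_0+\bar u<j\leq d}\omega_j\geq\frac1{k!}\sum_{u=0}^{e-1}\max(d-j_0-\bar u,0)^k.\]
Now $d-j_0-\bar u\geq d(1-\bar u/D)-(k+1)\theta d$. Using \eqref{eqRiemann}, $D=d+O(\theta d)$ and $e=m+O(\theta m)$, we obtain for large $d$
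\[ \mu(d,m)\geq h_{C_\theta}(d)-K_\theta m\geq\frac{d^{k+1}}{(k+1)!}\,\varphi\Big(\frac md\Big)-O(\theta md^k).\]
Choosing $\theta$ small in terms of $\epsilon$ completes the proof.
\end{proof}

\begin{corollary}\label{corRank}
For every $\epsilon>0$ there is a $\delta>0$ such that the following holds for all sufficiently large $d$. If $X$ is a very general member of a family of codimension $c\leq\delta d^{k+2}$, then
\[ \rho(X)\leq1+\big((k+1)!+\epsilon\big)\frac{c}{d^k}.\]
The constant $(k+1)!$ cannot be lowered.
\end{corollary}

\begin{proof}
Put $m=\rho(X)-1$, which we may assume to be positive. The family is contained in $\NL_{d,m}$. Let $\delta'$ correspond to a small $\epsilon'$ in Theorem~\ref{thmAsy}, and put $m'=\min(m,\lfloor\delta'd^2\rfloor)$. Since $\varphi(x)\geq x$,
\[ c\geq\mu(d,m')\geq\Big(\frac1{(k+1)!}-\epsilon'\Big)m'd^k.\]
If $\delta$ is small enough this forces $m'=m$, and the inequality follows. The family $\cL_{d-1}$ shows that the constant is optimal.
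\end{proof}

\begin{remark}
For $k=1$ every family has codimension $O(d^3)$. So an inequality as in Corollary~\ref{corRank} without any restriction on $c$ would imply that every smooth surface of degree $d$ in $\Ps^3$ has Picard number $O(d^2)$. As far as we know this is open.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge Studies in Advanced Mathematics 39, Cambridge University Press, 1993.

\bibitem{CDK} E.~Cattani, P.~Deligne and A.~Kaplan, On the locus of Hodge classes, \emph{J. Amer. Math. Soc.} 8 (1995), 483--506.

\bibitem{Dan} A.~Dan, On a conjecture by Griffiths and Harris concerning certain Noether--Lefschetz loci, \emph{Commun. Contemp. Math.} 17 (2015), 1550002.

\bibitem{Del} P.~Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971), 5--57.

\bibitem{EGH} D.~Eisenbud, M.~Green and J.~Harris, Cayley--Bacharach theorems and conjectures, \emph{Bull. Amer. Math. Soc.} 33 (1996), 295--324.

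\bibitem{Gre1} M.~Green, A new proof of the explicit Noether--Lefschetz theorem, \emph{J. Differential Geom.} 27 (1988), 155--159.

\bibitem{Gre2} M.~Green, Components of maximal dimension in the Noether--Lefschetz locus, \emph{J. Differential Geom.} 29 (1989), 295--302.

\bibitem{Gri} P.~Griffiths, On the periods of certain rational integrals I, II, \emph{Ann. of Math.} 90 (1969), 460--541.

\bibitem{GH} P.~Griffiths and J.~Harris, On the Noether--Lefschetz theorem and some remarks on codimension-two cycles, \emph{Math. Ann.} 271 (1985), 31--51.

\bibitem{Klo} R.~Kloosterman, On a conjecture on Hodge loci of linear combinations of linear subvarieties, arXiv preprint, December 2023.

\bibitem{Otw1} A.~Otwinowska, Composantes de petite codimension du lieu de Noether--Lefschetz: un argument asymptotique en faveur de la conjecture de Hodge pour les hypersurfaces, \emph{J. Algebraic Geom.} 12 (2003), 307--320.

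\bibitem{Otw2} A.~Otwinowska, Sur les vari\'et\'es de Hodge des hypersurfaces, arXiv preprint, 2004.

\bibitem{OS} A.~Otwinowska and M.~Saito, Monodromy of a family of hypersurfaces containing a given subvariety, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005), 365--386.

\bibitem{Voi1} C.~Voisin, Une pr\'ecision concernant le th\'eor\`eme de Noether, \emph{Math. Ann.} 280 (1988), 605--611.

\bibitem{Voi2} C.~Voisin, Composantes de petite codimension du lieu de Noether--Lefschetz, \emph{Comment. Math. Helv.} 64 (1989), 515--526.

\bibitem{VoiBook} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge Studies in Advanced Mathematics 77, Cambridge University Press, 2003.

\end{thebibliography}
\end{document}
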